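\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\DeclareMathOperator{\hht}{ht}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Av}{\mathbb E}
\newcommand{\cE}{\mathcal E}
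\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Ranks of elliptic curves with an isogeny of degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the elliptic curves over $\Q$ with a $3$-isogeny and $j\neq0$, ordered by height, have $2$-Selmer groups of average size $3$. Their average rank is therefore bounded, and we deduce that a positive proportion have rank $0$.
\end{abstract}

\maketitle

\section{Introduction}

Write an elliptic curve $E$ over $\Q$ as $y^2=x^3+Ax+B$, with $A,B\in\Z$ and no prime $p$ satisfying both $p^4\mid A$ and $p^6\mid B$, and put $\hht(E)=\max(4|A|^3,27B^2)$. Following the count of curves with given torsion by Harron--Snowden \cite{HS}, Pizzo--Pomerance--Voight \cite{PPV} counted the curves with a rational $3$-isogeny. These fall into two classes. The curves with $j=0$ are the twists of a single curve. The others of height at most $X$ form a set $\cE(X)$ with
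\[ \#\cE(X)\sim c_1X^{1/3}\log X,\qquad c_1>0. \]
Darda--Han \cite{DH} have since shown that the counts for the curves $X_0(N)$ of genus zero agree with the Batyrev--Manin conjecture for stacks.

Once a family has been counted, one wants to know its ranks. Bhargava--Shankar \cite{BS} proved that $\#\Sel_2(E)$ has average $3$ over all elliptic curves. For curves with a $3$-isogeny, the average rank has been bounded in three situations: by Bhargava--Elkies--Shnidman \cite{BES} for $j=0$ (see also Ruth \cite{Ruth}); by Bhargava--Klagsbrun--Lemke Oliver--Shnidman \cite{BKLS} for the quadratic twists of one curve; and by Bhargava--Ho \cite{BH} for curves with a rational point of order $3$. Each of these families meets $\cE(X)$ in a set of density zero, and we know of no earlier bound for the average rank in $\cE(X)$. We prove the following theorem.

\begin{thm}\label{thm:main}
We have
\[ \lim_{X\to\infty}\frac1{\#\cE(X)}\sum_{E\in\cE(X)}\#\Sel_2(E)=3. \]
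\end{thm}

This is the value given by the model of Poonen--Rains \cite{PR}. The same proof applies when the field generated by the kernel is fixed.

\begin{thm}\label{thm:fixed}
Fix a squarefree integer $D$. Order by height the elliptic curves over $\Q$ with a $3$-isogeny whose kernel generates $\Q(\sqrt D)$. Then the average size of $\Sel_2(E)$ is $3$.
\end{thm}

For $D=1$ these are the curves with a point of order $3$. Here Bhargava--Ho \cite[Theorem 1.1(f)]{BH} proved the upper bound, and equality was left open for want of a uniformity estimate. (Their height differs slightly from ours; our proof applies to either.)

\begin{cor}\label{cor:rank}
The limsup of the average rank in $\cE(X)$ is at most $3/2$. For each $s\in\{0,1\}$, the curves in $\cE(X)$ with $\dim\Sel_2(E)=s$ have positive lower density. In particular, a positive proportion have rank $0$.
\end{cor}

The case $s=1$ gives a positive proportion of rank $1$ if one assumes the finiteness of $\Sha$, or the $2$-converse theorem announced in \cite{OA}. We use neither. Since the ranks are small, the large Selmer groups produced by the isogeny must come from $\Sha$.

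\begin{cor}\label{cor:sha}
For each $z>0$, the curves in $\cE(X)$ with $\dim\Sha(E)[3]\ge z\sqrt{\log\log X}$ have lower density at least $(2\pi)^{-1/2}\int_z^\infty e^{-u^2/2}\,du$. For each $k$, the curves in $\cE(X)$ such that $E$ or its $3$-isogenous curve has $\dim\Sha[3]\ge k$ have density $1$.
\end{cor}

The difficulty is the logarithm found in \cite{PPV}. The curves with kernel field $\Q(\sqrt D)$ number about $X^{1/3}/|D|$, so every scale $|D|\ll X^{1/6}$ matters equally. We represent their Selmer elements by planes of covolume $O(P)$, where $P=X^{1/12}|D|^{-1/2}$, in the normalized lattice of binary cubic forms with a given double root modulo $D$. As $P$ may be a tiny power of $|D|$, the estimates can lose no power of $|D|$. They do not, because the planes in every lattice of rank $4$ form the same quadric, and because our lattices are rarely skew on average over $D$. For the lower bound we use global duality to replace a condition modulo $p^2$ on the curve by a condition of codimension two modulo $p$ on a different set of planes.

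Several ingredients come from earlier work. Pairs of binary cubic forms were used for $3$-torsion in \cite{BH}. Counting Selmer elements on a quadric by the circle method is due to Ruth \cite{Ruth} and Alp\"oge--Bhargava--Shnidman \cite{ABS}. We follow Bhargava--Gross \cite{BG} for orbits and local equidistribution, and Poonen \cite{PoB} for the adelic form of the method of \cite{BS}. The strategy of trading conditions modulo $p^2$ for conditions modulo $p$ is Bhargava's \cite{Bh}.

\subsection*{Contents}
Section \ref{sec:setup} parametrizes the curves and section \ref{sec:orbits} their Selmer elements. In section \ref{sec:lattices} we count planes in lattices. Section \ref{sec:upper} proves the upper bound, and section \ref{sec:asymp} sharpens it to an asymptotic. The corollaries are proved in section \ref{sec:app}.

\section{Setup}\label{sec:setup}

In this section, we choose coordinates on the family and record some elementary counts. Throughout, $C$ denotes a large constant and $\varpi$ a small positive one; both are absolute and may change from line to line.

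To a triple $t=(D,a,b)$ we attach $c=4Da^3-27b$ and the curve
\begin{equation}\label{eq:Et}
E_t\colon y^2=f(x)=x^3+D(ax+b)^2,\qquad \Delta=16D^2b^3c.
\end{equation}
The points $(0,\pm b\sqrt D)$ have order $3$. A translation of $x$ gives the short model with
\[ A=2Dab-\tfrac13D^2a^4,\qquad B=Db^2-\tfrac23D^2a^3b+\tfrac2{27}D^3a^6. \]
Let $\Sigma_p$ be the open and closed set of $t\in\Z_p^3$ such that $p^2\nmid D$, both $A,B\in\Z_p$, and not both $p^4\mid A$ and $p^6\mid B$. Its fibre $\Sigma_p(D)$ over $D$ contains $(a,b)=(0,1)$.

\begin{lem}\label{lem:param}
The triples $t\in\Z^3$ with $bc\ne0$ that lie in every $\Sigma_p$, taken up to the sign of $(a,b)$, correspond bijectively to elliptic curves over $\Q$ in minimal short form with a Galois stable subgroup of order $3$. For $p>3$, the set $\Sigma_p(D)$ is defined by the condition that not both $p\mid a$ and $p^3\mid b$.
\end{lem}

\begin{proof}
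The nonzero points of the subgroup have an integer $x$-coordinate $x_0$ \cite[\S2]{PPV}. Translate $x_0$ to $0$. As these points are flexes, the equation takes the form \eqref{eq:Et}, with $D$ squarefree and $(a,b)\in\Q^2$ unique up to sign. Since $Da^2$ and $Db^2$ are integers, so are $a$ and $b$. For the last statement, apply the same argument over $\Z_p$ to $(A/p^4,B/p^6)$.
\end{proof}

Let $\cF_D$ be the set of these triples with given $D$ and height at most $X$. Put
\[ P=X^{1/12}|D|^{-1/2}. \]
The height condition says that $(a/P,\,b/(DP^3))$ lies in a fixed semialgebraic set $\Omega$. This set is compact, because $A=B=0$ forces $a=b=0$. If $j\ne0$ then $a\neq0$, so $|D|\le C_0X^{1/6}$ for a constant $C_0$.

We prove Theorems \ref{thm:main} and \ref{thm:fixed} together. For the first, let $\cD$ be the set of squarefree $D$ with $|D|\le C_0X^{1/6}$; for the second, let $\cD$ consist of the one fixed $D$. In both cases $P\gg1$. Define
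\[ \cF=\bigcup_{D\in\cD}\cF_D,\qquad W=\sum_{D\in\cD}\frac{X^{1/3}}{|D|},\qquad n_D=|D|P^4\vol(\Omega)\prod_p\vol\Sigma_p(D)\asymp\frac{X^{1/3}}{|D|}. \]
Call a prime $p>3$ \textsf{exceptional} for $t$ if either $p\mid D$ and $p\mid b$, or $p\nmid D$ and $p^2\mid bc$. The letter $M$ denotes a large parameter, fixed as $X\to\infty$. When $D$ is fixed we take $M>|D|$.

\begin{lem}\label{lem:count}
\begin{enumerate}
\item[(a)] We have $\#\cF\sim\sum_{D\in\cD}n_D\asymp W$.
\item[(b)] At most $O(W/M)+o(W)$ triples in $\cF$ have an exceptional prime $p>M$.
\item[(c)] Fix a small $\eps>0$, and consider all triples of height at most $X$ with $X^\eps\le|D|\le X^{1/6-\eps}$. For squarefree $m$ prime to $6$, the proportion of them in a given class modulo $m$ is the relative measure of that class in $\prod_{p\mid m}\Sigma_p$, up to $O(m^CX^{-\eps/3})$.
\end{enumerate}
\end{lem}

\begin{proof}
Count lattice points, with M\"obius inversion over the $d\ll P$ prime to $6$ such that $d\mid a$ and $d^3\mid b$. This gives $\#\cF_D=n_D+O(|D|P^3)$, and (a) follows. With a congruence modulo $m$ the error is $O(m^C|D|P^3)$. Summing over squarefree $D$ in progressions gives (c).

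For (b), the triples with $a=0$ number $o(W)$. Given $D$ and $a\ne0$, the nonzero integers $b,c$ are $O(|D|P^3)$. So $O(|D|P^3/p^2)$ values of $b$ have $p^2\mid b$ or $p^2\mid c$. Any other exceptional prime divides both $Da$ and $b$, which allows $O(|D|P^3/p)$ values of $b$. Now sum over $a$, $D$ and $p>M$.
\end{proof}

\section{Orbits}\label{sec:orbits}

In this section, we represent Selmer elements by integral points on a quadric.

Let $G=\PGL_2$. We write binary forms as polynomials in $s$. On the space of binary quadratic forms, with basis $1,s,s^2$, let $\langle\,,\rangle$ be the discriminant pairing and $J$ its Gram matrix. Then $G=\mathrm{SO}(J)$. Let $V$ be the space of self-adjoint operators, on which $G$ acts by conjugation.

Given cubic forms $h=\sum h_is^i$ and $h'=\sum h_i's^i$, put $x_{ij}=h_ih'_j-h_jh'_i$. The B\'ezoutian $(h(s)h'(r)-h(r)h'(s))/(s-r)$ has a symmetric matrix of coefficients, and so defines
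\[
T=\begin{pmatrix}x_{10}&x_{20}&x_{30}\\x_{20}&x_{30}+x_{21}&x_{31}\\x_{30}&x_{31}&x_{32}\end{pmatrix}J\in V,\qquad
J=\begin{pmatrix}0&0&-2\\0&1&0\\-2&0&0\end{pmatrix}.
\]
This identifies $V$ equivariantly with $\bigwedge^2\mathrm{Sym}^3\otimes\det^{-3}$. We compute that $\tr T=x_{21}-3x_{30}$, and that the linear coefficient of the characteristic polynomial of $T$ is $-4q$, where
\[ q=x_{10}x_{32}-x_{20}x_{31}+x_{30}x_{21} \]
is the Pl\"ucker form. Let $Q\subset V$ be the cone $q=0$, and let $Q^*$ be the open subset where $T$ has distinct eigenvalues. A nonzero $T\in Q$ determines a plane $\Pi_T$ of cubic forms.

Let $k$ be a field of characteristic $0$ and let $T\in Q^*(k)$. Given $D\in k^\times$, define $t=(D,a,b)$ by $\tr T=Da$ and $\det T=-D^2b$. The characteristic polynomial of $T$ is
\[ \chi(x)=x^3-Dax^2+D^2b,\qquad \disc\chi=D^4bc. \]
Let $L=k[\eta]=k[x]/(\chi)$ and $\theta=-\eta^2/D$. From $\chi(x)\chi(-x)=D^3f(-x^2/D)$ we get
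\begin{equation}\label{eq:theta}
L=k[\theta]\simeq k[x]/(f),\qquad f'(\theta)=\chi'(\eta)(\eta/D)^2,\qquad \eta=Da+Db/\theta.
\end{equation}
Thus $H^1(k,E_t[2])$ is the group of classes of square norm in $L^\times/L^{\times2}$.

We recall the description of the orbits \cite[\S\S4--5]{BG}. The operator $T$ makes $k^3$ a free $L$-module of rank one, with pairing $\Tr(\delta xy/\chi'(\eta))$ for a class $\delta=\delta(T)\in H^1(k,E_t[2])$. By \eqref{eq:theta}, we may use $f'(\theta)$ in place of $\chi'(\eta)$. The map $T\mapsto\delta(T)$ is a bijection from the $G(k)$-orbits with polynomial $\chi$ to the classes whose pairing is isotropic. The stabilizer of $T$ is $E_t[2]$.

Call $T$ \textsf{soluble} if $\delta(T)$ lies in the image of $E_t(k)/2E_t(k)$. Over a local field, every class in this image is $x-\theta$ for a point $(x,y)$ with $y\ne0$. Using $f'(\theta)$, the vector $z=1$ then satisfies
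\begin{equation}\label{eq:z}
\langle z,z\rangle=0,\qquad\langle z,\theta z\rangle=-1.
\end{equation}
By the Hasse--Minkowski theorem, $\Sel_2(E_t)$ is therefore in bijection with the everywhere locally soluble $G(\Q)$-orbits with polynomial $\chi$.

Call $T\in Q^*(\Q)$ \textsf{generic} if $\delta(T)\ne1$, and call a cubic form \textsf{degenerate} if its discriminant vanishes.

\begin{lem}\label{lem:generic}
If $T$ is generic, then $\Pi_T$ contains no nonzero degenerate rational form.
\end{lem}

\begin{proof}
Otherwise, we may assume that $\Pi_T$ contains a multiple of $s^2$. Then $x_{10}=0$, so $e=s^2$ satisfies $\langle e,e\rangle=\langle e,Te\rangle=0$. Viewed in $L$, these equations say that $\delta e^2$ is a nonzero rational number. Its norm is a square, so it is a square itself, and $\delta=1$.
\end{proof}

For squarefree $D$, let $\Lambda_D$ be the lattice with basis $D,Ds,s^2,s^3$, and let $V_D=\bigwedge^2\Lambda_D$. So $V_D$ is defined in $\Z^6$ by
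\[ D^2\mid x_{10},\qquad D\mid x_{20},\,x_{30},\,x_{21},\,x_{31}. \]
Write $V_{D,p}=V_D\otimes\Z_p$. These lattices are preserved by the stabilizer $K_D=\prod_pK_{D,p}\subseteq G(\widehat\Z)$ of the point $s=0$ of $\mathbb P^1(\Z/D\Z)$. The index of $K_D$ is $\psi(D)=\prod_{p\mid D}(p+1)$.

\begin{lem}\label{lem:integral}
There is an integer $n_0$, composed of the primes $2$ and $3$, with the following property. If $D$ is squarefree and $T\in Q^*(\Q_p)$ is soluble with $a,b\in\Z_p$, then the $G(\Q_p)$-orbit of $T$ meets $n_0^{-1}V_{D,p}$.
\end{lem}

\begin{proof}
Let $\cO$ be the maximal order of $L$ and $\mathfrak r$ its Jacobson radical. Choose a fractional $\cO$-ideal $N$ with $N\subseteq N^\vee\subseteq\mathfrak r^{-1}N$. Choose a lattice $\cM\supseteq N$ maximal subject to $\langle x,x\rangle\in\Z_p$ for all $x\in\cM$. All maximal lattices are isometric \cite[91:2]{OM}, so we may move $\cM$ to a fixed lattice by $G(\Q_p)$. We have $2\cM\subseteq N^\vee$, so $2pT$ preserves $\cM$. This settles $p=2,3$.

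Let $p>3$. Then $\cM$ is self-dual and we may take $\cM=\Z_p^3$. Since $N\subseteq\cM\subseteq N^\vee$, the lattice $\cM$ is stable under $\mathfrak r$. We claim that it is stable under $\eta$ and $\theta$.

Write $\delta=x-\theta$ with $f(x)=y^2\ne0$. Consider a factor of $L$ in which $\theta$ reduces to a simple root of $f$ modulo $p$. This factor is unramified, and $f'(\theta)$ is a unit in it. The equation $f(x)=y^2$ shows that $\delta$ has even valuation there. So this factor does not contribute to $N^\vee/N$. In the remaining factors, $\theta$ reduces to the unique multiple root $r\in\F_p$. There $\eta$ reduces to $0$ if $r=0$, and to $Da+Db/r$ otherwise. Hence $\eta$ and $\theta$ act on $N^\vee/N$ as scalars, which proves the claim. If $p\nmid D$, we are done.

Suppose that $p\mid D$. Then $T^2=-D\theta\equiv0\pmod p$. If $T\not\equiv0$, the image of $T$ modulo $p$ is an isotropic line, which we move to the span of $s^2$ by $G(\Z_p)$. Then $p$ divides every $x_{ij}$ except $x_{32}$, and $q=0$ gives $p^2\mid x_{10}$.

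If instead $T=pT_0$, scale the vector $z$ of \eqref{eq:z} to a primitive vector $e\in\cM$. The number $\langle e,\theta e\rangle=-(p^2/D)\langle T_0e,T_0e\rangle$ has even valuation, so $p\mid\langle T_0e,T_0e\rangle$. Since $T_0^3=(\tr T_0)T_0^2+\det T_0$, also $p\mid\langle T_0e,T_0^2e\rangle$. Take $e'=T_0e$ if this is nonzero modulo $p$, and $e'=e$ otherwise. Then $\langle e',e'\rangle\equiv\langle e',T_0e'\rangle\equiv0\pmod p$. Moving the line of $e'$ modulo $p$ to that of $s^2$, we again have $p^2\mid x_{10}$.
\end{proof}

\begin{lem}\label{lem:unique}
Let $p>3$ and $T\in V_{D,p}\cap Q^*(\Q_p)$, and suppose that $p$ is not exceptional. Then $T$ is soluble, and $gT\in V_{D,p}$ only for $g\in K_{D,p}$.
\end{lem}

\begin{proof}
If $p\mid D$, then $f$ is Eisenstein, so $\cO=\Z_p[\theta]$ and $H^1(\Q_p,E_t[2])$ is trivial. If $p\nmid D$, then $\cO=\Z_p[\eta]$. In both cases $\Z_p^3$ is the unique self-dual $\cO$-lattice. When $p\mid D$, the line of $s^2$ is also determined, as the image of $T$ modulo $p$. This proves the second assertion.

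It remains to prove solubility when $p\nmid D$. Self-duality shows that $\delta$ is the class of a unit. Here $L$ is either unramified, or the product of $\Q_p$ and a ramified quadratic field. In either case the unit classes of square norm form a group of order $\#E_t(\Q_p)[2]$. It contains the image of $E_t(\Q_p)/2E_t(\Q_p)$, by the valuation argument in Lemma \ref{lem:integral} and the condition on the norm. That image has the same order, so the two are equal.
\end{proof}

For $p>3$, say that an integral $T$ is \textsf{regular} modulo $p$ if its reduction has minimal polynomial of degree $3$. The next lemma is the key to the lower bound. The orbits it produces need not be soluble at $p$.

\begin{lem}\label{lem:duality}
Let $t\in\Z^3$ with $bc\ne0$, and suppose that $p\nmid6Da$ and $p^2\mid bc$. Then at least $\frac14\#\Sel_2(E_t)-1$ generic $G(\Q)$-orbits with polynomial $\chi$ are soluble at every place other than $p$ and have a $G(\Q_p)$-conjugate that is integral and not regular modulo $p$.
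\end{lem}

\begin{proof}
Over $\Z_p$ we have $\chi=(x-r)((x-r')^2-d)$, with $r\not\equiv r'\pmod p$ and $v_p(d)=v_p(bc)\ge2$. So $\eta'=(\eta-r)(\eta-r')/p$ lies in $\cO$. A self-dual lattice stable under $\eta$ and $\eta'$ gives a conjugate of the required kind. If $v_p(d)\ge3$, then $\eta'\in\mathfrak r$, and the lattice $\cM$ of Lemma \ref{lem:integral} serves for every Selmer element.

Suppose that $v_p(d)=2$, so that $L$ is unramified at $p$. Let $H\subseteq H^1(\Q_p,E_t[2])$ be the group of unit classes. It is its own annihilator under the Tate pairing $(\,,)$. The class $\delta_0=-\disc(\chi)\chi'(\eta)$ has square norm and does not lie in $H$. For $\delta\in\delta_0H$, the valuations of $\delta/\chi'(\eta)$ are all even. Hence there is a self-dual $\cO$-lattice, and in particular the pairing is isotropic.

Let $\ob(\delta)$ be the Brauer class of the conic $\Tr(\delta x^2/f'(\theta))=0$. This is the period-index obstruction, a quadratic form whose polar form is the Tate pairing \cite{ON}, \cite[\S4]{PR}. It vanishes on $\delta_0H$, so
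\[ (\delta_0,u)=\ob(u)\qquad\text{for all }u\in H. \]
Let $I$ be the image at $p$ of the group of global classes that satisfy the Selmer conditions away from $p$. By Poitou--Tate duality $I=I^\perp$, and by Hilbert reciprocity $\ob$ vanishes on $I$. Therefore $\delta_0\in(I\cap H)^\perp=IH$. So some such global class $\delta_1$ localizes into $\delta_0H$.

At least a quarter of the elements $\delta\in\Sel_2(E_t)$ are trivial at $p$. For each of these, the class $\delta_1\delta$ is nontrivial and everywhere locally isotropic. It gives an orbit as required.
\end{proof}

\section{Planes in lattices}\label{sec:lattices}

In this section, we count points of $Q$ in the lattices $V_D$, uniformly in $D$.

Let $\Gamma_D=G(\Q)\cap K_D$, and let $\Av_D$ denote the mean over $g\in G(\R)/\Gamma_D$. Represent $g$ by a matrix of determinant $\pm1$ and put
\[ \Lambda=|D|^{-1/2}g\Lambda_D,\qquad\text{so that}\qquad \textstyle\bigwedge^2\Lambda=D^{-1}gV_D. \]
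The lattice $\Lambda$ has covolume $1$. The alternating form $[h,h']=\tr(h\wedge h')$ is integral on $\Lambda$, with Pfaffian $\pm3$. By the transference theorem, the successive minima of $\Lambda$ satisfy
\begin{equation}\label{eq:minima}
\lambda_1\lambda_4\asymp\lambda_2\lambda_3\asymp1.
\end{equation}
Let $\lambda^*$ be the least length of a nondegenerate vector of $\Lambda$, and put
\[ \alpha=\max(1,1/\lambda_1),\qquad\gamma=\max(1,1/\lambda^*). \]
We first give an upper bound that is valid for every $g$.

\begin{lem}\label{lem:crude}
The number of generic $T\in V_D$ with $|gT|\ll|D|P$ is $O_\eps(P^{4+\eps}\gamma^2)$.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_4$ be a reduced basis of $\Lambda$, and write $gT/D=\sum_{i<j}y_{ij}\,e_i\wedge e_j$. Then
\[ y_{12}y_{34}-y_{13}y_{24}+y_{14}y_{23}=0,\qquad |y_{ij}|\ll P/(\lambda_i\lambda_j). \]
Put $\beta=1/\lambda_2\gg1$. By \eqref{eq:minima}, each of the three products is $O(P^2)$. Moreover $y_{12},y_{13}\ll P\alpha\beta$, and the other coordinates are $O(P)$. We may assume that some generic $T$ is counted. We claim that then $\alpha\beta\ll P\gamma^2$, and that $\alpha\ll\gamma$ if this $T$ has $y_{24}=y_{34}=0$.

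If $y_{34}\ne0$, then $\alpha\beta\ll P$. If $y_{34}=0$, the plane $\Pi=g\Pi_T$ meets the span of $e_1,e_2$. By Lemma \ref{lem:generic}, the discriminant does not vanish identically on this span. So $e_2+ne_1$ is nondegenerate for some $0\le n\le4$, and $\beta\ll\gamma$. If now $y_{24}\ne0$, then $\alpha\ll P\beta$, as needed.

There remains the case $y_{24}=y_{34}=0$, in which either $e_1\in\Pi$ or $\Pi$ lies in the span of $e_1,e_2,e_3$. If $e_1$ is nondegenerate, then $\alpha\ll\gamma$. If $[e_1,e_2]$ or $[e_1,e_3]$ is nonzero, then $\lambda_1\lambda_3\gg1$, so $\alpha\ll\beta\ll\gamma$. Otherwise $\Pi\subset e_1^\perp$ and $e_1$ has a double root. The forms with this double root make up an isotropic plane, rational for $\Lambda$. It lies in $e_1^\perp$ and so meets $\Pi$, contrary to Lemma \ref{lem:generic}. The claim follows.

By the divisor bound, the solutions in which some product is nonzero number $O(P^{4+\eps}+P^{3+\eps}\alpha\beta)$. Those in which all products vanish but $(y_{24},y_{34})\ne0$ number $O(P^3\alpha\beta)$. Those with $y_{24}=y_{34}=0$ number $O(P\alpha\beta\cdot P\alpha\beta^{-1}\cdot P)=O(P^3\alpha^2)$. The claim now gives the result.
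\end{proof}

The exponent of the logarithm in the next lemma is less than $1$, which is what we need.

\begin{lem}\label{lem:moment}
For $1\le Y\ll X^{1/6}$ we have
\[ \sum_{\substack{Y\le|D|<2Y\\ D\ \mathrm{squarefree}}}\Av_D\big[\gamma^2\alpha^{1/12}\big]\ll Y(\log X)^{175/192}. \]
\end{lem}

\begin{proof}
The $G(\Z)$-translates of $\Lambda_D$ are the $\psi(D)$ lattices $\Lambda_{D,v}$ of integral forms with a double root at $v\in\mathbb P^1(\Z/D\Z)$. So we may average over $v$, and over $g$ in a Siegel set for $G(\Z)$. On this set there is a parameter $u\gg1$, with measure $u^{-3}\,du$, such that
\[ |gh|\asymp\max(u^3|h_3|,\,u|h_2|,\,u^{-1}|h_1|,\,u^{-3}|h_0|). \]

We first show that for $R\le X$,
\begin{equation}\label{eq:divisor}
\Av_1\sum_{\substack{h\in\Z^4,\ \disc h\ne0\\|gh|\le R}}2^{\omega(\disc h)}\ll R^4(\log X)^{7/4}.
\end{equation}
(Sharper estimates of this kind are in \cite{CKPS}; an inequality of van der Corput's type suffices here.) Let $n\ge1$ and $i=\lfloor\omega(n)/4\rfloor$. At least a quarter of the sets of $i$ prime divisors of $n$ have product at most $n^{1/4}$. As $\binom{4i}{i}(7/4)^i\gg16^i$, we get
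\[ 2^{\omega(n)}\ll\sum_{d\mid n,\ d\le n^{1/4}}\mu^2(d)(7/4)^{\omega(d)}. \]
In \eqref{eq:divisor} we have $\disc h\ll R^4$, so $d\ll R$. Also $(h_3,h_2)\ne0$, so $u\ll R$. Fix $(h_3,h_2)$, with greatest common divisor $e$. Modulo a prime $p\nmid e$, a degenerate form with these leading coefficients is determined by its multiple root, so there are at most $p$ of them. Hence $O(R^2u^4\gcd(d,e)/d)$ pairs $(h_1,h_0)$ have $d\mid\disc h$. The weighted sum over $d$ is $O(R^2u^4e^{1/2}(\log X)^{7/4})$. The sum of $e^{1/2}$ is $O(R^2u^{-4})$ over pairs with $h_3\ne0$, and $O((R/u)^{3/2})$ over pairs with $h_3=0$. Integrating over $1\ll u\ll R$ gives \eqref{eq:divisor}.

Now let $y\ge1$. A primitive vector of $\Lambda_{D,v}$ has the form $eh$, where $e\mid D$, the form $h$ is primitive in $\Z^4$, and $D/e$ divides $\disc h$. The form $h$ determines $v$ modulo $D/e$, so the proportion of possible $v$ is at most $e/|D|$. Given $e$ and a nondegenerate $h$, there are at most $2\cdot2^{\omega(\disc h)}$ choices of $D$. So \eqref{eq:divisor} gives
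\begin{equation}\label{eq:gamma}
\sum_D\Av_D[1_{\gamma>y}]\ll\sum_{e\ge1}\frac eY\Big(\frac{\sqrt Y}{ey}\Big)^4(\log X)^{7/4}\ll Yy^{-4}(\log X)^{7/4}.
\end{equation}

Next suppose that $\Lambda$ has a nonzero degenerate vector shorter than $1/y$. The region $u>y^{1/4}$ has measure $O(y^{-1/2})$. Outside it, the coefficients of $h$ are $O(|D|^{1/2}y^{-1/4}/e)$. There are $O(R^2)$ nonzero degenerate forms $l^2l'$ with coefficients at most $R$, since $\sum_l(R/|l|^2)^2\ll R^2$. So this event has probability $O(y^{-1/2}\sum_{e\mid D}1/e)$, and
\begin{equation}\label{eq:alpha}
\sum_D\Av_D[1_{\alpha>y}]\ll Y\big(y^{-1/2}+y^{-4}(\log X)^{7/4}\big).
\end{equation}
The left sides of \eqref{eq:gamma} and \eqref{eq:alpha} are also $O(Y)$. Integrating over $y$, we find
\[ \sum_D\Av_D[\gamma^3]\ll Y(\log X)^{21/16},\qquad\sum_D\Av_D[\alpha^{1/4}]\ll Y(\log X)^{7/64}. \]
H\"older's inequality with exponents $3/2$ and $3$ completes the proof.
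\end{proof}

When $\alpha$ is small we use the circle method. Let $\mu_v$ be the Leray measure $dx/dq$ on $Q(\Q_v)$, and let $\mu=\mu_\infty\mu_{\mathrm f}$ be the product of these measures. We have $\mu_p(Q(\Z_p))=(1-p^{-3})/(1-p^{-2})$. The following lemma is classical, and we recall the proof for the sake of uniformity.

\begin{lem}\label{lem:circle}
Let $w\colon\Z^6\to[0,1]$ have period $m$. Let $F$ be smooth and supported in $[-1,1]^6$, with derivatives of order at most $6$ bounded by $1$. Then for $R\ge1$,
\[ \sum_{x\in Q(\Z)}w(x)F(x/R)=R^4\int F\,d\mu_\infty\int_{Q(\widehat\Z)}w\,d\mu_{\mathrm f}+O(m^CR^{15/4}). \]
\end{lem}

\begin{proof}
We may assume $m\le R$. Write $q=x'\cdot x''$ with $x',x''\in\Z^3$, and let $\mathcal S(z)=\sum_xw(x)F(x/R)e^{2\pi izq(x)}$. Write $z=k/r+\beta$, with $\gcd(k,r)=1$, $r\le R$ and $|\beta|\le1/(rR)$. Put $H=r(1+R^2|\beta|)$. Poisson summation in $x''$ gives
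\[ \mathcal S(z)\ll m^CR^3\Big(\sum_{|n|\le mR}(1+R\|zn\|)^{-2}\Big)^3\ll m^CR^6H^{-3}, \]
because only $O(R/H)$ integers $|n|\le R$ have $\|zn\|\le1/R$. So the arcs with $H>R^{1/4}$ contribute $O(m^CR^{15/4})$. The other arcs have total length $O(R^{-3/2})$. On them, we replace the sum over each class modulo $mr$ by an integral, with total error $O(m^CR^5H)$. This again costs $O(m^CR^{15/4})$. The normalized complete sums are $O(m^Cr^{-3})$, and the normalized oscillatory integrals are $O((1+R^2|\beta|)^{-3})$. So the singular series and integral may be completed at the same cost, and they are the stated densities.
\end{proof}

\section{An upper bound}\label{sec:upper}

In this section, we count orbits with the Selmer conditions imposed at the primes up to $M$.

Give $G$ its Tamagawa measure, so that $\vol G(\Z_p)=1-p^{-2}$ and $\vol(G(\A)/G(\Q))=2$. There is a constant $\iota\in\Q^\times$ such that, at every place $v$,
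\begin{equation}\label{eq:jac}
\int_{Q(\Q_v)}\Theta\,d\mu_v=|\iota|_v\iint\sum_{T}\frac1{\#G_T(\Q_v)}\int_{G(\Q_v)}\Theta(gT)\,dg\;d(\tr)\,d(\det).
\end{equation}
Here $T$ runs over the orbits in $Q^*(\Q_v)$ with the given trace and determinant. This is the usual change of variables (compare \cite{BS,BG}) restricted to $q=0$. Indeed, on $V$ the Jacobian is a function of the characteristic polynomial that is invertible away from the discriminant and homogeneous of degree $6-(1+2+3)=0$, so it is constant.

We allow some extra local conditions. Fix a finite set $S$ of primes $\ell>3$, and for each of them an open and closed $G(\Q_\ell)$-stable set $U_\ell\subseteq Q^*(\Q_\ell)$. Let $\rho_\ell(D)$ be the probability of lying in $U_\ell$, when $(a,b)\in\Sigma_\ell(D)$ and then a soluble orbit are chosen uniformly. Put $\rho(D)=\prod_{\ell\in S}\rho_\ell(D)$.

Given $D$, call $T\in Q^*(\Q_v)$ \textsf{admissible} if it is soluble, lies in $U_v$ when $v\in S$, and satisfies $t\in\Sigma_p$ when $v=p$ or the height condition when $v=\infty$. Let $\Psi_p$ be the characteristic function of $n_0^{-1}V_{D,p}$ divided by $\vol K_{D,p}$. Let $\Psi_\infty(T)=F_0(T/(DP))$, where $F_0\ge0$ is continuous, compactly supported, and equal to $1$ on a large ball. Define
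\[ \Phi_v(T)=\Psi_v(T)\Big/\int_{G(\Q_v)}\Psi_v(gT)\,dg \]
for admissible $T$, and $\Phi_v(T)=0$ otherwise. Put $\Phi=\prod_v\Phi_v$.

By Lemma \ref{lem:integral} we have $\Phi_p\le\Psi_p$. Also $\Phi_\infty\ll\Psi_\infty$: a basis adapted to $L\simeq\R^3$ or $\R\times\mathbb C$ shows that a real orbit has a representative bounded in terms of its eigenvalues. Each $\Phi_v$ is continuous outside a closed null set. As $D$ varies, only finitely many functions $\Phi_p$ occur for each $p$, since $\Phi_p$ depends only on $D$ modulo a fixed power of $p$. As a function of $T/(DP)$, the function $\Phi_\infty$ depends only on the sign of $D$.

For a function $\Theta=\Theta_\infty\Theta_{\mathrm f}\ge0$ on $Q(\A)$ that is invariant under $K_D$, put
\[ I_D(\Theta)=\int_{G(\A)/G(\Q)}\sum_{T\ \mathrm{generic}}\Theta(gT)\,dg=2\,\Av_D\sum_{T\ \mathrm{generic}}\Theta_\infty(gT)\Theta_{\mathrm f}(T). \]
The second equality holds because $G(\A)=G(\R)K_DG(\Q)$. Unfolding the integral gives
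\begin{equation}\label{eq:unfold}
I_D(\Phi)=\sum_{t\in\cF_D}\frac{\#\{\delta\in\Sel_2(E_t):\delta\ne1,\text{ and its orbit lies in }U_\ell\text{ for all }\ell\in S\}}{\#E_t(\Q)[2]}.
\end{equation}
On the other hand, $\#(E(\Q_v)/2E(\Q_v))=|2|_v^{-1}\#E(\Q_v)[2]$. So \eqref{eq:jac} and the product formula give
\begin{equation}\label{eq:mass}
\int\Phi\,d\mu=n_D\,\rho(D).
\end{equation}

Take $M$ larger than the primes in $S$ and those dividing $6\iota$. Let $\Phi^M\ge\Phi$ be obtained from $\Phi$ by replacing $\Phi_p$ with $\Psi_p$ for all $p>M$. For these primes,
\begin{equation}\label{eq:ratio}
\frac{\int\Psi_p\,d\mu_p}{\int\Phi_p\,d\mu_p}=\frac{|D|_p^4\,\mu_p(Q(\Z_p))}{\vol(K_{D,p})\,|D|_p^3\,(1-p^{-4})}=\begin{cases}1+O(p^{-2}),&p\nmid D,\\1+O(p^{-1}),&p\mid D.\end{cases}
\end{equation}

\begin{prop}\label{prop:trunc}
For any subset $\cD'\subseteq\cD$ we have
\[ \sum_{D\in\cD'}I_D(\Phi^M)=2\sum_{D\in\cD'}n_D\,\rho(D)+O(W/M)+o(W). \]
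\end{prop}

\begin{proof}
By \eqref{eq:mass} and \eqref{eq:ratio}, the sum of $\int\Phi^M\,d\mu$ over $\cD'$ is $\sum n_D\rho(D)+O(W/M)$. We may approximate $\Phi_\infty$ from above and below by smooth functions, and $\Phi_p$ for $p\le M$ by locally constant $K_{D,p}$-invariant functions, changing the integrals by as little as we please. Only finitely many functions are involved. It therefore suffices to prove, for such an approximation $\Theta$ to $\Phi^M$, that
\[ \sum_{D\in\cD}\Big|I_D(\Theta)-2\int\Theta\,d\mu\Big|=o(W). \]

Fix a small absolute constant $\kappa>0$, and call $g$ \textsf{good} if $\alpha\le P^\kappa$. In the coordinates given by a reduced basis of $\Lambda$, the quadric is still $q=0$. The change of coordinates and its inverse have norm $O(\alpha^2)$. Note that $1/\vol K_D\asymp\psi(D)$. So for good $g$, Lemma \ref{lem:circle} with $R\asymp\alpha^2P$ gives
\begin{equation}\label{eq:good}
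\sum_{T\in Q(\Q)}\Theta_\infty(gT)\Theta_{\mathrm f}(T)=\int\Theta\,d\mu+O\big(m^C\psi(D)P^{31/8}\big),
\end{equation}
where $m$ is the period of $\Theta_{\mathrm f}$ on $n_0^{-1}V_D$. If $g$ is not good, Lemma \ref{lem:crude} shows that the sum over generic $T$ is
\[ \ll\psi(D)P^{4+\eps}\gamma^2\ll\psi(D)P^{4-\varpi}\gamma^2\alpha^{1/12}, \]
and the same bound holds for $\int\Theta\,d\mu$. Thus these errors total
\[ O(\mathcal R_D),\qquad\text{where }\mathcal R_D=\psi(D)P^{4-\varpi}\,\Av_D[\gamma^2\alpha^{1/12}]. \]
As $\psi(D)\ll|D|\log\log X$, Lemma \ref{lem:moment} gives
\begin{equation}\label{eq:error}
\sum_{Y\le|D|<2Y}\mathcal R_D\ll X^{1/3}(Y/X^{1/6})^{\varpi/2}(\log X)^{11/12}.
\end{equation}
Summing over dyadic $Y$, we get $\sum_{D\in\cD}\mathcal R_D=o(W)$ for either choice of $\cD$.

It remains to remove the nongeneric $T$ from \eqref{eq:good}. Call a prime $\ell$ \textsf{suitable} for $t$ if $\ell\nmid6Dbc$ and $\chi$ has exactly one root modulo $\ell$. For $\ell\nmid D$, this happens with probability $\frac12+O(1/\ell)$, and then one of the two soluble classes is nontrivial. So the condition
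\begin{equation}\label{eq:sift}
\text{$\ell$ is not suitable, or $\delta(T)$ is trivial at $\ell$}
\end{equation}
has density $\frac34+O(1/\ell)$. A nongeneric $T$ satisfies it for every $\ell$. Apply \eqref{eq:good} with \eqref{eq:sift} imposed at $k$ fixed primes, all larger than a bound $\ell_0>M$. The $D$ divisible by one of these primes carry weight $O(kW/\ell_0)+o(W)$. Hence the nongeneric $T$ contribute $O((4/5)^kW+kW/\ell_0)+o(W)$. Let $\ell_0\to\infty$ and then $k\to\infty$.
\end{proof}

Since $\Phi\le\Phi^M$, letting $M\to\infty$ gives the upper bound
\begin{equation}\label{eq:upper}
\sum_{D\in\cD}I_D(\Phi)\le2\sum_{D\in\cD}n_D\,\rho(D)+o(W).
\end{equation}

\begin{cor}\label{cor:sift}
Suppose that sets $U_\ell$ are given for infinitely many primes $\ell$, with $\rho_\ell(D)\le4/5$ whenever $\ell\nmid D$. For each $\eps>0$ there is a finite set $S$ of these primes such that, for large $X$, at most $\eps W$ pairs $(t,\delta)$ with $t\in\cF$ and $1\ne\delta\in\Sel_2(E_t)$ lie in $U_\ell$ for all $\ell\in S$.
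\end{cor}

\begin{proof}
Combine \eqref{eq:unfold} and \eqref{eq:upper}, choosing $S$ as at the end of the preceding proof.
\end{proof}

\section{An asymptotic}\label{sec:asymp}

In this section, we show that the primes larger than $M$ have little effect. We need the sieve of Ekedahl \cite{Ek} for polynomials with large coefficients. The proof follows Poonen \cite[\S5]{Po}.

\begin{lem}\label{lem:sieve}
Let $2\le Z\le R\le H$. Let $F_1,F_2\in\Z[x_1,\dots,x_n]$ be coprime over $\Q$, of bounded degree, with coefficients at most $H$ in absolute value. Consider the $x\in\Z^n$ with $|x|\le R$ such that $F_1(x)$ and $F_2(x)$ have a common prime factor $p>Z$ not dividing the content of $F_1$. Their number is $O(R^nZ^{-1}\log H)$, with a constant depending only on $n$ and the degrees.
\end{lem}

\begin{proof}
A single prime contributes $O(R^n/Z)$, so we may discard any $O(\log H)$ primes. We may therefore ignore the contents of the polynomials below, and assume that $F_1$ and $F_2$ are irreducible. We use induction on $n$, the case of constant polynomials being trivial. We may suppose that $F_1$ involves $x_n$.

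Write $x=(x',x_n)$. The resultant of $F_1,F_2$ in $x_n$ is a nonzero polynomial in $x'$, whose zeros account for $O(R^{n-1})$ points $x$. For any other $x'$ there are $O(\log H)$ possible primes $p$. Each allows $O(R/Z)$ values of $x_n$, unless all the coefficients of $F_1(x',\cdot)$ vanish modulo $p$. These coefficients are polynomials in $x'$ with no common factor. So two bounded integer combinations of them are coprime, and the inductive hypothesis applies.
\end{proof}

From now until the end of this section, $\Phi$ is formed with $S=\emptyset$.

\begin{prop}\label{prop:tail}
Fix $\eps>0$ and let $\cD_\eps=\{D\in\cD:P\ge X^\eps\}$. Then
\[ \sum_{D\in\cD_\eps}\big(I_D(\Phi^M)-I_D(\Phi)\big)\ll W/M+o(W). \]
\end{prop}

\begin{proof}
By Lemma \ref{lem:unique}, we need only bound the contribution to $I_D(\Phi^M)$ of the $T$ with an exceptional prime $p>M$. Put $Z=P^{80\kappa}$. Call $T$ \textsf{special} at $p$ if either $p\mid D$ and $p\mid b$, or $p\nmid D$ and $T$ is nilpotent or not regular modulo $p$. By \eqref{eq:error}, the $g$ that are not good contribute $O(X^{1/3-\varpi\eps})$ in all. We distinguish three cases.

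\emph{Case 1: there is an exceptional prime with $M<p\le Z$.} Being exceptional at $p$ is a condition of period $p^2$. By Lemma \ref{lem:unique}, \eqref{eq:jac} and \eqref{eq:ratio}, its density for the measure $\Psi_p\,d\mu_p$ is $O(p^{-2})$ if $p\nmid D$ and $O(p^{-1})$ if $p\mid D$. Apply \eqref{eq:good} to a majorant of $\Phi^M$ with this condition imposed, and sum over $p$ and $D$. The main terms give $O(W/M)$. The errors give $o(W)$, if $\kappa$ is small enough.

\emph{Case 2: $T$ is special at some $p>Z$.} We show that all such $T$ contribute
\begin{equation}\label{eq:special}
O(X^{1/3-\varpi\eps}).
\end{equation}
Let $g$ be good. In a reduced basis of $\Lambda$, the point $n_0T$ becomes a decomposable vector $y\in\bigwedge^2\Z^4$ with $|y|\le P_1$, where $P_1\asymp\alpha^2P$. Write $y=h\wedge h'$, with $h$ primitive and $|h|^2\ll|h||h'|\ll P_1$. The lattice $h\wedge\Z^4$ has rank $3$ and covolume $|h|^2$, and is generated by vectors of length at most $|h|$. So a given $h$ accounts for $O(P_1^3/|h|^2)$ vectors $y$. Thus the $h$ with $|h|\le P_1^{1/2}Z^{-1/10}$ account for $O(P_1^4Z^{-1/5})$ vectors. In the remaining cases, $h$ and $h'$ both have length at most some $R\asymp P_1^{1/2}Z^{1/10}$.

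The nilpotent and the nonregular operators form subvarieties of dimension $3$ in $Q$, which has dimension $5$. Their preimage in the space of pairs of cubic forms therefore has codimension $2$. Fix two coprime integer polynomials vanishing on this preimage. They also vanish on its reduction modulo every large prime. Now express them in the reduced basis. As in Lemma \ref{lem:moment}, we may work with $\Lambda_{D,v}$ and with $g$ in the Siegel set. There $u^3\ll\alpha|D|^{1/2}$, since $D\Z^4\subseteq\Lambda_{D,v}$. So the new coefficients are at most $X^C$, and the contents change only at primes dividing $D$. By Lemma \ref{lem:sieve}, $O(R^8Z^{-1}\log X)$ pairs $(h,h')$ are special at a prime $p>Z$ not dividing $D$.

On $V_D$ we have $b\equiv-4(x_{20}/D)^2x_{32}\pmod D$. So for $p\mid D$ with $p>Z$, the function $b$ is a nonzero polynomial in $(h,h')$ modulo $p$. These $O(\log X)$ primes therefore also account for $O(R^8Z^{-1}\log X)$ pairs.

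Altogether there are $O(P_1^4Z^{-1/5}\log X)=O(P^{4-8\kappa}\log X)$ points. Multiplying by $\psi(D)$ and summing over $\cD_\eps$ gives \eqref{eq:special}.

\emph{Case 3: neither of the above.} Now every exceptional prime $p>M$ satisfies $p>Z$, $p\nmid Da$ and $p^2\mid bc$, and $T$ is regular modulo $p$. We unfold the integral and bound the contribution of one triple $t$.

At such a prime, a self-dual lattice on which $T$ is regular is free over $\Z_p[\eta]$. Any two of these lattices differ by an element of $(\cO^\times/\Z_p[\eta]^\times)[2]$, a group of order at most $8$. So the orbital integral at $p$ is at most $8$. At all other places it is at most $1$. The classes $\delta$ that occur satisfy the Selmer conditions except at primes dividing $bc$, so they number at most $C^{\omega(bc)}\#\Sel_2(E_t)$. Hence $t$ contributes at most $X^{o(1)}\#\Sel_2(E_t)$.

Now apply Lemma \ref{lem:duality} at one of these primes. By Lemma \ref{lem:integral}, each orbit that it supplies contributes at least $1/4$ to the quantity bounded in \eqref{eq:special}. For each $D$ there are $O(|D|P^4/Z)$ triples $t$ in this case, as in Lemma \ref{lem:count}(b). So the sum of $\#\Sel_2(E_t)$ over all these triples is $O(X^{1/3-\varpi\eps})$, and Case 3 contributes $o(W)$.
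\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorems \textup{\ref{thm:main}} and \textup{\ref{thm:fixed}}]
The $D\notin\cD_\eps$ contribute $O(\eps W)+o(W)$ to $\sum n_D$. Apply Propositions \ref{prop:trunc} and \ref{prop:tail} to $\cD_\eps$, and let $M\to\infty$ and $\eps\to0$. This gives a lower bound matching \eqref{eq:upper}. By \eqref{eq:unfold} and Lemma \ref{lem:count}(a),
\[ \sum_{t\in\cF}\frac{\#\Sel_2(E_t)-1}{\#E_t(\Q)[2]}\sim2\,\#\cF. \]
If $E_t(\Q)[2]\ne0$, then $\chi$ has a root modulo every $\ell$. For $\ell\nmid D$ this has probability $\frac23+O(1/\ell)$. So by Corollary \ref{cor:sift} we may remove the denominators, and $\#\Sel_2(E_t)$ has average $3$ over $\cF$.

A curve has at most two stable subgroups of order $3$, and by the Weil pairing two such subgroups generate different fields. So for fixed $D$, each curve comes from exactly two triples. This proves Theorem \ref{thm:fixed}.

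For Theorem \ref{thm:main}, we must discard the triples with $j=0$ and those whose curve has two stable subgroups. They number $O(X^{1/3})$, by the formula for $A$ and by \cite[\S2]{PPV}. In the first case $(\tr T)^4+6\tr T\det T=0$. In the second case $\Delta$ is a cube, since $[\Q(E_t[3]):\Q]$ is prime to $3$, and so $16(4(\tr T)^3+27\det T)$ is a cube. Modulo a prime $\ell\equiv1\pmod3$ not dividing $D$, these conditions have probability $O(1/\ell)$ and $\frac13+O(1/\ell)$. By Corollary \ref{cor:sift}, these triples carry $o(W)$ Selmer elements. Every remaining curve comes from exactly two triples, and the theorem follows.
\end{proof}

\section{Applications}\label{sec:app}

We conclude by proving the two corollaries. Here $\cD$ is the full range of $D$.

An average of $3$ does not by itself force any Selmer group to vanish, since half of them could have order $2$ and half order $4$. We combine Corollary \ref{cor:sift} with the twisting method of Mazur--Rubin \cite{MR}.

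\begin{proof}[Proof of Corollary \textup{\ref{cor:rank}}]
The first statement follows from $2\rk E(\Q)\le\#\Sel_2(E)$.

By Theorem \ref{thm:main}, at least $\frac13-o(1)$ of the triples in $\cF$ have $\dim\Sel_2(E_t)\le1$. Using Lemma \ref{lem:count}(b), fix $M$ so that at most $1\%$ of the triples have an exceptional prime $p>M$. Apply Lemma \ref{lem:count}(c), and Corollary \ref{cor:sift} with the condition \eqref{eq:sift}, to the primes $\ell\equiv1\pmod{8\prod_{p\le M}p}$. We obtain a finite set $S$ of these primes with the following property. For all but $2\%$ of the triples, some $\ell\in S$ is suitable, and every nontrivial Selmer element is nontrivial at some suitable $\ell\in S$.

So for large $X$, at least a quarter of the triples have $\dim\Sel_2(E_t)\le1$, have no exceptional prime $p>M$, and have a suitable $\ell\in S$ at which $\Sel_2(E_t)$ localizes injectively. Let $E=E_t$ be such a curve and $E^{(\ell)}$ its quadratic twist by $\ell$.

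We use the following facts from \cite[\S2]{MR}. The local conditions for a curve and a quadratic twist agree at a place that splits in the twisting field. They agree at an odd unramified prime $p$ if the reduction is good, or is multiplicative with $v_p(\Delta)$ odd, or if $E(\Q_p)[2]=0$. They intersect trivially at an odd ramified prime of good reduction. Finally, by Kramer's congruence, the two Selmer dimensions differ modulo $2$ by the sum of the codimensions of these intersections in the local conditions.

In our case the conditions agree away from $\ell$, and at $\ell$ they are distinct lines. So $\Sel_2(E^{(\ell)})$ also localizes injectively at $\ell$, and has dimension at most $1$. By parity, its dimension is $1-\dim\Sel_2(E)$. Both curves lie in $\cE(\ell^6X)$, and each curve arises from boundedly many triples. So for each $s\in\{0,1\}$, there are $\gg X^{1/3}\log X$ curves of Selmer dimension $s$ in $\cE((\max S)^6X)$.
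\end{proof}

The last proof rests on a central limit theorem for Tamagawa ratios. Such theorems were proved for other families by Klagsbrun--Lemke Oliver \cite{KLO} and Chan--Verzobio \cite{CV}.

\begin{proof}[Proof of Corollary \textup{\ref{cor:sha}}]
Let $\phi\colon E_t\to E'$ be the isogeny. Cassels' formula \cite{Cas} gives
\[ \dim\Sel_\phi(E_t)-\dim\Sel_{\hat\phi}(E')=\tau+O(1),\qquad\tau=\sum_{p>3}\tau_p, \]
where $\tau_p=\log_3(c_p(E')/c_p(E_t))$ is the logarithmic ratio of the orders of the cokernel and the kernel of $\phi$ on $\Q_p$-points. Hence
\begin{equation}\label{eq:sha}
\dim\Sha(E_t)[3]\ge\tau-\rk E_t(\Q)-O(1),\qquad\dim\Sha(E')[3]\ge-\tau-\rk E_t(\Q)-O(1).
\end{equation}

Each $\tau_p$ is bounded. It vanishes for $p\mid D$, since the kernels of $\phi$ and $\hat\phi$ are then ramified. The number of primes dividing $\gcd(a,b)$ has bounded mean, so we may ignore them. At the other primes $E_t$ is semistable. The Tate curve shows that $\tau_p=-1$ if $p\mid b$ and $(\frac Dp)=1$, that $\tau_p=1$ if $p\mid c$ and $(\frac{-3D}p)=1$, and that $\tau_p=0$ otherwise. Each of the values $\pm1$ is taken on a union of classes modulo $p$ of relative measure $1/(2p)+O(p^{-2})$ in $\Sigma_p$.

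Restrict to the triples of Lemma \ref{lem:count}(c), which omits a proportion $O(\eps)$. We argue as in Billingsley \cite{Bil}. By that lemma and the bound $|bc|\ll X^{1/2}$, the primes $p>X^{1/\log\log X}$ contribute $O_\eps(\log\log\log X)$ to the mean of $\sum|\tau_p|$. By the same lemma, each moment of the sum over the smaller primes agrees, up to $o(1)$, with that of a sum of independent bounded variables. This latter sum has mean $O(1)$ and variance asymptotic to $\log\log X$. Letting $\eps\to0$, we find that $\tau/\sqrt{\log\log X}$ tends in distribution to the standard normal law.

By Corollary \ref{cor:rank}, $\rk E_t(\Q)/\sqrt{\log\log X}$ tends to $0$ in probability. Both assertions now follow from \eqref{eq:sha}.
\end{proof}

\end{document}
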